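\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
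\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\pagestyle{plain}

\title{S-duality for vertex algebras of linear quivers via arc spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the S-dualities of Argyres--Seiberg and Gaiotto for vertex algebras. First, the subregular Drinfeld--Sokolov reduction of Arakawa's trinion vertex algebra for $SL_n$ is the $\beta\gamma$-system of rank $n^2$. Next, the BRST reduction attached to any superconformal linear quiver with special unitary gauge groups is a genus zero vertex algebra of class $\cS$. Finally, we establish the dual descriptions in which a quiver tail is coupled to a trinion. In particular, the vertex algebra of $SU(3)$ gauge theory with six flavors is the BRST reduction by $\fsl_2$ of the tensor product of $L_{-3}(E_6)$ with a $\beta\gamma$-system of rank two. The proofs use the method of Linshaw and Song, in which a vertex algebra is identified through the invariants of an arc space.
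\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cosets and arc spaces}
Throughout, $G=SL_n(\C)$ and $\fg=\fsl_n$ with $n\geq 2$, and $J_\infty X$ is the arc space of a scheme $X$. In \cite{LS}, Linshaw and Song describe many affine cosets of free field algebras by a method that they introduced with Schwarz \cite{LSS}. One filters the ambient vertex algebra so that it degenerates to the functions on an arc space, finds the invariants of the arc group by geometry, and lifts the generating invariants to fields.

One of their examples is the $\beta\gamma$-system $\cB$ of rank $n^2$, which has two commuting actions of the affine vertex algebra $V^{-n}(\fg)$ at the critical level. The coset of one action satisfies
\begin{equation}\label{eq:LS}
\gr\big(\cB^{\fg[t]}\big)\cong \C[J_\infty Y],\qquad Y=\{(X,D^+,D^-)\in \fgl_n\times\C^2 \mid \det X=D^+D^-\}.
\end{equation}
The coset of both actions is the subregular $\cW$-algebra at the critical level; this was conjectured in \cite{CGL} and proved in \cite{LS}. Here we use \eqref{eq:LS}, and the same method applied to BRST reductions, to solve a problem coming from four-dimensional gauge theory.

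\subsection{Vertex algebras of class $\cS$}
Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees attach a vertex algebra to every four-dimensional $\cN=2$ superconformal field theory \cite{BLL}. Two families of these vertex algebras concern us, and both have rigorous definitions.

The first comes from linear quivers. Let $\mathbf n=(n_1,\dots,n_r)$ be integers $n_j\geq 2$, put $n_0=n_{r+1}=0$, and assume that
\begin{equation}\label{eq:conformal}
m_j:=2n_j-n_{j-1}-n_{j+1}\geq 0,\qquad j=1,\dots,r.
\end{equation}
Write $\cS(V,W)$ for the $\beta\gamma$-system of $\Hom(V,W)$. The vertex algebra of the gauge theory with group $\prod_j SU(n_j)$ and $m_j$ flavors at the $j$th node is the relative BRST cohomology
\begin{equation}\label{eq:quiver}
\cQ(\mathbf n)=H\Big(\bigoplus_{j=1}^r\fsl_{n_j},\ \bigotimes_{j=1}^r\cS(\C^{n_{j-1}}\oplus\C^{m_j},\C^{n_j})\Big).
\end{equation}

The second consists of the genus zero vertex algebras of class $\cS$, predicted in \cite{BPRR} and constructed by Arakawa \cite{Ar2}. A sphere with $b$ full punctures gives a vertex algebra $\bV_b$ with $b$ commuting actions of $V^{-n}(\fg)$, and $\bV_3$ is called the trinion. Given partitions $\lambda_1,\dots,\lambda_b$ of $n$, applying the Drinfeld--Sokolov reduction for $\lambda_i$ to the $i$th action gives a vertex algebra $\bV(\lambda_1,\dots,\lambda_b)$. The partitions
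$$\one=(1^n),\qquad \sigma=(n-1,1)$$
label the full and the simple punctures. In a list of partitions, an exponent indicates repetition.

\subsection{The S-duality problem}
According to Argyres and Seiberg \cite{AS} and Gaiotto \cite{Ga}, every theory in the first family belongs to the second, and so has dual descriptions involving trinions. The resulting isomorphisms of vertex algebras are among the predictions of \cite{BLL,BPRR}. The closest earlier results known to us are the following.
\begin{enumerate}
\item Arakawa \cite{Ar2} proved that the algebras $\bV_b$ are closed under gluing. He also showed that $\bV_3\cong\cB$ for $n=2$, which settles the problem in that case, and that $\bV_3\cong L_{-3}(E_6)$ for $n=3$.
\item The reduction of $L_{-3}(E_6)$ to free fields was worked out in \cite{BPRR}.
\item The dualities have been studied for characters \cite{GRRY}, and the Argyres--Seiberg duality has been tested on Higgs branches \cite{GNT}.
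\item The BRST reductions of gauge theories have recently been studied in their own right. See \cite{BG} for formality, and \cite{ADS} for vanishing, simplicity and associated varieties in several families.
\end{enumerate}
To our knowledge, the general identification of the two families has remained open. We prove it for all $n$.

\begin{thm}\label{thm:A}
For all $n\geq 2$, we have $\bV(\one,\one,\sigma)\cong\cB$, compatibly with the two actions of $V^{-n}(\fg)$.
\end{thm}

\begin{thm}\label{thm:B}
Let $\mathbf n$ satisfy \eqref{eq:conformal}, and let $n=\max_j n_j$. Let $\lambda$ and $\mu$ be the partitions of $n$ whose column lengths are the positive terms of $n_1-n_0,\,n_2-n_1,\dots$ and of $n_r-n_{r+1},\,n_{r-1}-n_r,\dots$, respectively. Then $\cQ(\mathbf n)$ is concentrated in degree zero, and as vertex algebras
$$\cQ(\mathbf n)\cong\bV(\lambda,\sigma^{r+1},\mu).$$
\end{thm}

\begin{thm}\label{thm:C}
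For all $n\geq 3$, there is an isomorphism of vertex algebras
$$\cQ(\underbrace{n,\dots,n}_{n-2})\cong H\Big(\fsl_2\oplus\cdots\oplus\fsl_{n-1},\ \cS(\C,\C^2)\otimes\cdots\otimes\cS(\C^{n-2},\C^{n-1})\otimes\bV_3\Big),$$
where $\fsl_{n-1}\subseteq\fg$ acts on $\bV_3$ at one puncture. In particular,
$$H\big(\fsl_3,\ \cS(\C^6,\C^3)\big)\cong H\big(\fsl_2,\ \cS(\C,\C^2)\otimes L_{-3}(E_6)\big).$$
\end{thm}

The last isomorphism is the Argyres--Seiberg duality. Theorem \ref{thm:tail} gives the corresponding statement for an arbitrary quiver tail.

\subsection{The role of arc spaces}
Arc spaces enter twice. For Theorem \ref{thm:A}, we embed $\cB$ in $\bV(\one,\one,\sigma)$ and use \eqref{eq:LS} to show that its commutant is trivial. For the other two theorems, we compute the invariants of the arc group of a non-reductive subgroup of $SL_m$, and lift them, to realize a $\beta\gamma$-system as a reduction of the chiral differential operators on $SL_m$ (Theorem \ref{thm:arc}). This lets us replace a gauge group by a smaller one inside a BRST complex.

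In physics, this replacement is the Higgs mechanism that produces quiver tails \cite{Ga}. It is also a chiral analogue of the transfer of generalized Whittaker models under the theta correspondence, due to Gomez and Zhu \cite{GZ}. Reductions of chiral differential operators on a group by a subgroup go back to \cite{GMS,AG}.

\section{Vertex algebras}
We work over $\C$, and vertex algebras may have an odd part. Two fields \emph{commute} if their OPE is regular. Products of fields are normally ordered, and $(a;q)_\infty=\prod_{i\geq 0}(1-aq^i)$. \emph{Currents} of a Lie algebra $\fr$ at level $\kappa$ are even fields $J_\xi$, linear in $\xi\in\fr$, with
$$J_\xi(z)J_\eta(w)\sim\kappa(\xi,\eta)(z-w)^{-2}+J_{[\xi,\eta]}(w)(z-w)^{-1}.$$
For $\fsl(W)$, level $k\in\C$ means $\kappa(\xi,\eta)=k\tr(\xi\eta)$. The Killing form of $\fr$ is $\kappa_\fr$.

\subsection{$\beta\gamma$-systems}
The algebra $\cS(V,W)$ is freely generated by the entries of a $\Hom(V,W)$-valued field $x$ and a $\Hom(W,V)$-valued field $p$. The nontrivial OPEs are $p_{ai}(z)x_{jb}(w)\sim\delta_{ab}\delta_{ij}(z-w)^{-1}$. The fields
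\begin{equation}\label{eq:currents}
\tr(px\xi),\quad \xi\in\fsl(V),\qquad\qquad -\tr(p\eta x),\quad \eta\in\fsl(W),
\end{equation}
are commuting currents at levels $-\dim W$ and $-\dim V$.

Let $\theta(\xi)=-\xi^T$. We take $\cB=\cS(V,V')$, where $V$ and $V'$ are copies of $\C^n$. Its two actions of $V^{-n}(\fg)$ are those in \eqref{eq:currents}, the second one composed with $\theta$. Transposition of $x$ and $p$ exchanges them.

\subsection{Chiral differential operators}
Let $S=SL(W)$, and let $g$ be the matrix of coordinate functions on $S$. The vertex algebra $\cD^k_S$ of \cite{GMS,AG} is generated by the commutative algebra $\C[J_\infty S]$, with $g$ of weight $0$, and by weight one currents $J^L_\eta$ of $\fsl(W)$ at level $k$. It contains currents $J^R_\eta$ at level $-k-2\dim W$ which commute with the $J^L_\eta$, and
$$(J^L_\eta)_{(0)}\,g=-\eta g,\qquad (J^R_\eta)_{(0)}\,g=g\eta.$$
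Filtering by the number of currents in a monomial gives $\gr\cD^k_S\cong\C[J_\infty T^*S]$.

\subsection{BRST reduction}
\begin{defn}
A \emph{gauge datum} $(\fr,\cA)$ consists of a Lie algebra $\fr=\fl\ltimes\fu$ with $\fl$ semisimple and $\fu$ nilpotent, a vertex algebra $\cA$ graded by weights in $\frac12\Z_{\geq0}$, and currents of $\fr$ in $\cA$ at level $-\kappa_\fr$. Each current must be a sum of terms of weight at most $1$. The currents of $\fl$ must have weight $1$, and their zero modes must act locally finitely.
\end{defn}

Fix a basis $e_i$ of $\fr$, adapted to whichever decomposition is in use. The ghost system $\cE(\fr)$ has odd generators $b_\xi$ of weight $1$ and degree $-1$, and $c^i$ of weight $0$ and degree $1$, with $b_{e_i}(z)c^j(w)\sim\delta_{ij}(z-w)^{-1}$. Put
$$Q=\sum_iJ_{e_i}c^i-\frac12\sum_{i,j}b_{[e_i,e_j]}c^ic^j\in\cA\otimes\cE(\fr).$$
Then $Q_{(0)}^2=0$, and
\begin{equation}\label{eq:db}
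Q_{(0)}b_\xi=J_\xi+\sum_ib_{[\xi,e_i]}c^i.
\end{equation}
The relative complex $C(\fr,\cA)$ consists of the $\fl$-invariant elements in which the $c^i$ dual to $\fl$ occur only with derivatives. Its cohomology $H(\fr,\cA)$ is a vertex algebra.

Suppose that $\fr=\fr_1\ltimes\fr_2$. Then
\begin{equation}\label{eq:split}
Q=Q_1+Q_2,
\end{equation}
where $Q_2$ is the element $Q$ for $\fr_2$, and $Q_1$ is the element $Q$ for $\fr_1$ formed with the \emph{extended currents} $\hat J_\xi=J_\xi+\sum_{e_i\in\fr_2}b_{[\xi,e_i]}c^i$. These commute with $Q_2$. Indeed, the simple pole vanishes by invariance, and the coefficient of $c^i$ in the double pole is $-\kappa_\fr(\xi,e_i)+\tr_{\fr_2}(\ad\xi\ad e_i)=0$. Hence $Q_1$ and $Q_2$ commute.

Our complexes are unbounded in both directions, so we record exactly when a reduction can be carried out in stages.

\begin{lemma}\label{lem:stages}
Let $(\cC,d)$ be a differential graded vertex algebra with a weight grading preserved by $d$, such that the elements of weight at most $w$ lie in finitely many degrees, for each $w$. Let $\delta$ be an odd derivation which preserves degree, does not raise weight, and satisfies $\delta^2=d\delta+\delta d=0$. Suppose that
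\begin{itemize}
\item[(i)] $H^i(\cC,d)=0$ for $i<0$ and for $i\gg0$;
\item[(ii)] $\delta$ is acyclic on $H^i(\cC,d)$ for each $i>0$.
\end{itemize}
Then $H(\cC,d+\delta)\cong H(H^0(\cC,d),\delta)$ as vertex algebras. An element of $\cC^0$ killed by $d$ and $\delta$ has corresponding classes on the two sides.
\end{lemma}

\begin{proof}
Consider a subquotient of $\cC$ which is graded by weight and degree and is stable under $d$ and $\delta$. If it is acyclic for $d$, it is acyclic for $d+\delta$. For the component of highest degree of a $(d+\delta)$-cocycle has the form $du$, and subtracting $(d+\delta)u$ lowers the highest degree without raising the weight. This can be repeated only finitely many times.

Put $\tau_i=\cC^{<i}\oplus\ker(d|_{\cC^i})$. Then $\tau_0$ is a vertex subalgebra, and $\tau_0\to H^0(\cC,d)$ is a surjective homomorphism with $d$-acyclic kernel. It is therefore a quasi-isomorphism for $d+\delta$. For $i>0$, the surjection $\tau_i/\tau_{i-1}\to H^i(\cC,d)$ has $d$-acyclic kernel, so $\tau_i/\tau_{i-1}$ is $(d+\delta)$-acyclic by (ii). Finally, $\cC/\tau_i$ is $d$-acyclic for large $i$. Hence the inclusion $\tau_0\to\cC$ is also a quasi-isomorphism for $d+\delta$.
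\end{proof}

We apply this to $C(\fr,\cA)$, with $d$ and $\delta$ the zero modes of the two terms of \eqref{eq:split}, in either order. The degree counts only the ghosts belonging to $d$, and the isomorphism preserves the total ghost degree. Since taking invariants of a semisimple Lie algebra is exact, $H(\cC,d)$ may be computed before imposing the relative conditions belonging to $\delta$.

\begin{lemma}\label{lem:linear}
Let $(\fr_1\ltimes\fa,\ \cA\otimes\cS)$ be a gauge datum, where $\fa$ is abelian and $\cS$ is a $\beta\gamma$-system of rank $\dim\fa$ with generators of weights $0$ and $1$. Suppose that the currents of a basis of $\fa$ are the weight one generators of $\cS$. Then
$$H(\fr_1\ltimes\fa,\ \cA\otimes\cS)\cong H(\fr_1,\cA),$$
where the currents of $\fr_1$ in $\cA$ are obtained by deleting all monomials that contain a generator of $\cS$.
\end{lemma}

\begin{proof}
With $d=(Q_2)_{(0)}$, the complex $\cS\otimes\cE(\fa)$ is a tensor product of Koszul complexes and de Rham complexes of affine lines. Projection onto the vacuum is thus a quasi-isomorphism to $\C$. Now apply Lemma \ref{lem:stages}.
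\end{proof}

\subsection{Drinfeld--Sokolov reduction}\label{sec:DS}
Let $\lambda$ be a partition of $n$ with column lengths $d_1\geq\cdots\geq d_s>0$, and put $d_j=0$ for $j>s$. Write $V=V_1\oplus\cdots\oplus V_s$ with $\dim V_j=d_j$. Choose $f\in\fg$ which kills $V_1$ and maps $V_j$ injectively into $V_{j-1}$ for $j\geq2$. Then $f$ has Jordan type $\lambda$, and the decomposition of $V$ defines an even good grading, which we use throughout. Put
$$\fn_\lambda=\bigoplus_{i<j}\Hom(V_i,V_j).$$
In a BRST complex, $\fn_\lambda$ always acts by the shifted currents $J_\xi+\tr(f\xi)$. For a $V^{-n}(\fg)$-module $M$, write $H_\lambda(M)$ for the cohomology of $M\otimes\cE(\fn_\lambda)$. Note that $H_\one(M)=M$.

Choose a Jordan basis for $f$ adapted to the $V_j$. Let $h$ be the diagonal matrix which satisfies $[h,f]=-f$ and has trace zero on every Jordan block. We grade $H_\lambda(M)$ by subtracting the eigenvalue of $h$ from the weight. Thus if $[h,e_i]=ae_i$, then $b_{e_i}$ and $c^i$ acquire the weights $1-a$ and $a$. If $M$ is a vertex algebra with a conformal vector $\omega$ for which the currents are primary, this grading comes from the conformal vector $\omega+\partial J_h+\omega^{\mathrm{gh}}$, where $\omega^{\mathrm{gh}}$ gives the ghosts these weights \cite{KRW}.

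Let $\KL$ be the category of graded $V^{-n}(\fg)$-modules on which the action of $\fg[t]$ integrates to $J_\infty G$. For a dominant weight $\nu$, let $E_\nu$ be the simple $G$-module, with character $\chi_\nu$. The Weyl module $\mathbb V_\nu\in\KL$ has character
$$\ch\mathbb V_\nu(z)=\chi_\nu(z)\prod_{m\geq1}\det(1-q^m\Ad z)^{-1},\qquad z\in G.$$
We need the following known results.

\begin{thm}\label{thm:DS}
\begin{enumerate}
\item On $\KL$, the functor $H_\lambda$ is concentrated in degree zero, and is therefore exact \cite{Ar1}.
\item $\ch H_\sigma(\mathbb V_\nu)=\chi_\nu(q^{-h})\,w(q)$, where $w(q)^{-1}=(q^{n/2};q)^2_\infty\prod_{j=1}^{n-1}(q^j;q)_\infty$ \cite{Ar1}.
\item $H_{(n)}$ is nonzero on the simple graded quotient of every $\mathbb V_\nu$ \cite{FG}, and hence on every nonzero object of $\KL$.
\item $H_\lambda(\cD_G^{-n})$ is simple. Its associated graded algebra is the ring of functions on the arc space of a smooth symplectic variety, the product of $G$ and a slice \cite{Ar1,Ar2}, so the simplicity criterion of \cite{AM} applies.
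\end{enumerate}
\end{thm}

Let $\cC$ be a differential graded vertex algebra with closed currents of degree zero that make it a complex in $\KL$. Then
\begin{equation}\label{eq:commute}
H(H_\lambda(\cC))\cong H_\lambda(H(\cC))
\end{equation}
as vertex algebras. To see this, apply the exact functor $H_\lambda$ to the homomorphisms from the algebra of cocycles to $\cC$ and to $H(\cC)$.

\subsection{Vertex algebras of class $\cS$}
Suppose that $\cM$ and $\cM'$ contain currents $J$ and $J'$ of $\fg$ at level $-n$. Their \emph{gluing} is $H(\fg,\cM\otimes\cM')$, formed with the currents $J_{\theta(\xi)}+J'_\xi$. The twist by $\theta$ lets us orient all punctures alike. When $\cB$ is glued along its second action, the two twists cancel.

\begin{thm}[\cite{Ar2}; see also \cite{BN}]\label{thm:Ar}
There are vertex algebras $\bV_b$, $b\geq1$, with $b$ commuting actions of $V^{-n}(\fg)$, each making $\bV_b$ an object of $\KL$, such that the following hold.
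\begin{enumerate}
\item $\bV_2\cong\cD_G^{-n}$ and $H_{(n)}(\bV_{b+1})\cong\bV_b$.
\item Every permutation of the actions is induced by an automorphism of $\bV_b$. The gluing of $\bV_a$ and $\bV_b$, for $a+b\geq3$, is concentrated in degree zero and is isomorphic to $\bV_{a+b-2}$, compatibly with the remaining actions.
\item For $b\geq3$, $\bV_b$ is conformal, with currents of weight one. For each action, it is free over $U(t^{-1}\fg[t^{-1}])$ and cofree over $U(t\fg[t])$. Its character is
$$\sum_\nu c_\nu(q)^{b-2}\prod_{k=1}^b\ch\mathbb V_\nu(z_k),\qquad c_\nu(q)=\frac{q^{\langle\nu,\rho\rangle}(q;q)_\infty^{n-1}}{\prod_{\alpha>0}(1-q^{\langle\nu+\rho,\alpha\rangle})}.$$
\item $\bV_3\cong\cB$ for $n=2$, and $\bV_3\cong L_{-3}(E_6)$ for $n=3$.
\end{enumerate}
\end{thm}

We set $\bV(\lambda_1,\dots,\lambda_b)=H_{\lambda_1}\cdots H_{\lambda_b}(\bV_b)$, where $H_{\lambda_i}$ uses the $i$th action. By \eqref{eq:commute}, the order of the reductions is immaterial, and the gluing property (2) continues to hold along full punctures.

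\section{The method of arc spaces}
We begin with the character of the coset in \eqref{eq:LS}, giving the generators of $\cB$ weight $\frac12$.

\begin{lemma}\label{lem:coset}
For either action of $\fg$ on $\cB$,
$$\ch\cB^{\fg[t]}=\frac{(q^n;q)_\infty}{(q;q)_\infty^{n^2}\,(q^{n/2};q)_\infty^2}.$$
\end{lemma}

\begin{proof}
We use \eqref{eq:LS}, which is proved in \cite[Section 4]{LS}. The entries of $X$ have weight $1$, and $D^\pm$ have weight $n/2$. It suffices to show that the coefficients of $\det X(t)-D^+(t)D^-(t)$ form a regular sequence. They are homogeneous, and on the subspace $X(t)=0$ the first $m$ of them cut out a union of linear spaces of codimension $m$. The claim follows.
\end{proof}

For the rest of this section, let $W=W'\oplus E$, with $m=\dim W$, $e=\dim E>0$ and $\dim W'\geq2$. Let $\iota:E\to W$ be the inclusion, and put $S=SL(W)$ and $\fs=\fsl(W)$. The stabilizer of $\iota$ in $S$ is
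$$K=SL(W')\ltimes\Hom(W',E),$$
and its Lie algebra $\fk$ has Killing form $(2m-e)\tr_W$. Put $\cD=\cD_S^{-e}$. The currents $J^R$ have level $e-2m$, so they make $(\fk,\cD)$ a gauge datum.

For any rational $J_\infty K$-module $N$, we have
\begin{equation}\label{eq:deRham}
H^i\big(\fk[t],\fsl(W');\ \C[J_\infty K]\otimes N\big)\cong\begin{cases}N,&i=0,\\0,&i>0,\end{cases}
\end{equation}
by evaluation at the identity. Indeed, the Chevalley complex is the tensor product of $N$ with the de Rham complex of the affine space $J_\infty K/SL(W')$. The same holds for $S$, relative to $\fs$.

\begin{thm}\label{thm:arc}
\begin{enumerate}
\item There is an isomorphism $\cS(E,W)\cong H^0(\fk,\cD)$ which sends $x$ to $g\iota$, and sends $-\tr(p\eta x)$ to $J^L_\eta$ for $\eta\in\fs$.
\item $H^i(\fk,\cD)=0$ for $i<0$ and for $i\gg0$.
\item For $i>0$, every $e\times e$ minor of the matrix $x_{(-1)}$ acts locally nilpotently on $H^i(\fk,\cD)$.
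\end{enumerate}
\end{thm}

\begin{proof}
Let $X=\Hom(E,W)$, and let $U\subseteq X$ be the set of injective maps. The map $g\mapsto g\iota$ is a $K$-torsor $S\to U$, trivial wherever a fixed maximal minor is nonzero. The complement of $U$ has codimension $m-e+1\geq3$.

Filter $C(\fk,\cD)$ by the number of currents and ghosts $b$ in a monomial. This filtration is finite in each weight. The associated graded differential is the sum of a Koszul differential, for the arcs of the moment map $T^*S\to\fk^*$, and a Chevalley differential. The components of this moment map are among the linear coordinates on the second factor of $T^*S=S\times\fs^*$. Hence the cohomology of the associated graded complex is
$$H^i\big(\fk[t],\fsl(W');\ \C[J_\infty(S\times\fk^\perp)]\big).$$
Now $J_\infty(S\times\fk^\perp)$ is affine, and is a $J_\infty K$-torsor over $J_\infty T^*U$. Applying \eqref{eq:deRham} to the \v Cech complex of the cover by nonvanishing minors identifies this cohomology with
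\begin{equation}\label{eq:E1}
H^i(J_\infty T^*U,\cO)=H^i(U,\cO_U)\otimes_{\C[X]}\C[J_\infty T^*X].
\end{equation}
This proves (2). For $i>0$, each element of \eqref{eq:E1} is killed by a power of each maximal minor. Since $x_{(-1)}$ preserves the weight and the filtration, (3) follows.

By the codimension bound, $H^0(U,\cO_U)=\C[X]$ and $H^1(U,\cO_U)=0$. Thus the invariant ring of $J_\infty K$ is $\C[J_\infty T^*X]$, and every invariant lifts to a cocycle. We obtain an isomorphism of Poisson vertex algebras
\begin{equation}\label{eq:grH0}
\gr H^0(\fk,\cD)\cong\C[J_\infty T^*X].
\end{equation}

It remains to find the OPEs of the lifts. The torus in $S$ which acts by scalars on $W'$ and on $E$ normalizes $K$ and centralizes $SL(W')$. Its right action grades the complex by \emph{charge}. We normalize this so that $x=g\iota$ has charge $1$. The fiber coordinates of $T^*X$ then have charge $-1$, and $J^L_\eta$ has charge $0$. By \eqref{eq:grH0}, the fiber coordinates have unique lifts $p_{ai}$ of weight $1$ and charge $-1$. Their OPEs with $x$ are given by the Poisson bracket. They commute with one another, because \eqref{eq:grH0} has no nonzero element of charge $-2$ and weight at most $1$. This defines a homomorphism $\cS(E,W)\to H^0(\fk,\cD)$, which is bijective by \eqref{eq:grH0}.

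Finally, $J^L_\eta$ and $-\tr(p\eta x)$ have the same symbol. Their difference is therefore a $\C[X]$-linear combination of the entries of $\partial x$. It has charge $0$, so it vanishes.
\end{proof}

The reduction of $\cD$ on the other side is known \cite{AG}. We include a proof because we need the explicit form of the isomorphism.

\begin{lemma}\label{lem:unit}
Let $(\fs,\cD\otimes\cN)$ be a gauge datum with currents $J^L_\eta+J^\cN_\eta$. Its cohomology is concentrated in degree zero, and is isomorphic to $\cN$. The isomorphism sends $J^R_\eta$ to $J^\cN_\eta$, and sends a cocycle in $\C[J_\infty S]\otimes\cN$ to its value at the identity.
\end{lemma}

\begin{proof}
Filter as above, placing $\cN$ in filtration degree zero. By \eqref{eq:deRham} for $S$, the cohomology of the associated graded complex is $(\C[J_\infty S]\otimes\cN)^{\fs[t]}$. This coset is a vertex subalgebra consisting of cocycles, so it maps isomorphically onto the cohomology. Evaluation at the identity is a homomorphism of vertex algebras, and it identifies the coset with $\cN$.

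Write $g\eta g^{-1}=\sum_i\phi^ie_i$ with $\phi^i\in\C[S]$, and let $\Omega$ be the weight one subspace of $\C[J_\infty S]$. Comparing symbols gives $J^R_\eta\in-\sum\phi^iJ^L_{e_i}+\Omega$. The element $\sum\phi^ib_{e_i}$ is invariant, and its differential lies in $\sum\phi^i(J^L_{e_i}+J^\cN_{e_i})+\Omega$. No ghosts occur here, since the relative complex has none in weight one and degree zero. So $J^R_\eta$ is cohomologous to an element of $\sum\phi^iJ^\cN_{e_i}+\Omega$, whose value at the identity is $J^\cN_\eta$.
\end{proof}

\section{The case of one simple puncture}
In this section we prove Theorem \ref{thm:A}. The case $n=2$ is Theorem \ref{thm:Ar}(4), so assume $n\geq3$, and put $\cT=\bV(\one,\one,\sigma)$. This is a purely even conformal vertex algebra with an action of $G\times G$.

Choose a basis $u,v_1,\dots,v_{n-1}$ of $V$ with $u\in V_1$, $v_j\in V_j$, and $fv_j=v_{j-1}$ for $j\geq2$. Then $hu=0$ and $hv_j=(j-\frac n2)v_j$.

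\begin{lemma}\label{lem:char}
\begin{enumerate}
\item $\cT$ is graded by $\frac12\Z_{\geq0}$, with finite-dimensional weight spaces $\cT_\Delta$. We have $\cT_0=\C$ and $\cT_{1/2}\cong(V\boxtimes V)\oplus(V^*\boxtimes V^*)$.
\item Each of $\C\boxtimes\C$, $\fg\boxtimes\C$ and $\C\boxtimes\fg$ occurs exactly once in $\cT_1$.
\item For either action of $\fg$, the cosets $\cT^{\fg[t]}$ and $\cB^{\fg[t]}$ have the same graded dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\bV_3$ as a module for the third action, and filter it by the submodules generated by the elements of weight at most $\Delta$. By freeness, the successive quotients are sums of Weyl modules. Since $H_\sigma$ is exact and commutes with direct limits, Theorems \ref{thm:DS}(2) and \ref{thm:Ar}(3) give
\begin{equation}\label{eq:chT}
\ch\cT=w(q)\sum_\nu c_\nu(q)\chi_\nu(q^{-h})\,\ch\mathbb V_\nu(z_1)\ch\mathbb V_\nu(z_2).
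\end{equation}
Let $h^+$ be the dominant conjugate of $h$. The entries of $\rho-h^+$ are $\lfloor n/2\rfloor$ copies each of $\frac12$ and $-\frac12$, in decreasing order, with a $0$ in the middle if $n$ is odd. So the term $\nu=\sum\nu^i\omega_i$ starts in weight
$$\langle\nu,\rho-h^+\rangle=\frac12\sum_i\nu^i\min(i,n-i).$$
This is $0$ only for $\nu=0$, and $\frac12$ only for $E_\nu=V,V^*$. On these two modules the largest eigenvalue of $h$ is simple, which proves (1). A term with $\nu\neq0$ contributes only copies of $E_\nu\boxtimes E_\nu$ to $\cT_1$. Since $c_0(q)=\prod_{j=2}^n(q^j;q)_\infty$, the term $\nu=0$ contributes each module in (2) once.

By cofreeness, $H^i(\fg[t],\fg;\bV_3)=0$ for $i>0$. Applying the exact functor $H_\sigma$ to the Chevalley complex gives the same vanishing for $\cT$. Hence $\ch\cT^{\fg[t]}$ is the Euler characteristic of that complex, which is the coefficient of $\chi_0(z_1)$ in $\ch\cT\cdot\prod_{m\geq1}\det(1-q^m\Ad z_1)$. At $z_2=1$, this equals $w(q)c_0(q)(q;q)_\infty^{1-n^2}$. This is the series in Lemma \ref{lem:coset}.
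\end{proof}

\begin{lemma}\label{lem:simple}
$\cT$ has no proper nonzero graded ideal, and $L_1\cT_1=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:commute} and Theorem \ref{thm:Ar}(1), $H_{(n)}(\cT)\cong H_\sigma(\cD_G^{-n})$, which is simple. By Theorem \ref{thm:DS}(1) and (3), the functor $H_{(n)}$ would carry a proper nonzero graded ideal of $\cT$ to a proper nonzero ideal. This proves the first claim.

In a nonnegatively graded conformal vertex algebra with weight zero space $\C$, the operator $L_1$ commutes with $a_{(0)}$ whenever $a$ has weight one. It therefore kills $a_{(0)}a'$ for all $a,a'$ of weight one. So the currents of $\bV_3$ are primary, and $L_1$ kills each nontrivial isotypic component of $\cT_1$.

The trivial component is spanned by the Heisenberg field of the $\cW$-algebra $H_\sigma(\mathbb V_0)\subseteq\cT$. This field is
$$J_\zeta+\sum_{e_i\in\fn_\sigma}b_{[\zeta,e_i]}c^i,$$
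where $\zeta$ is the traceless part of the projection onto $\C u$. The operator $L_1$ of $\omega+\partial J_h+\omega^{\mathrm{gh}}$ sends $J_\zeta$ to a multiple of $\tr(h\zeta)=0$. It sends $b_{e_i}c^i$ to a fixed multiple of $1-2a$, where $[h,e_i]=ae_i$. The only root vectors in $\fn_\sigma$ that do not commute with $\zeta$ are the maps $u\mapsto v_j$ with $2\leq j\leq n-1$. Each has $\zeta$-weight $-1$ and $a=j-\frac n2$. Since $\sum_{j=2}^{n-1}(n+1-2j)=0$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We first show that the skew-symmetric form $a_{(0)}a'$ on $\cT_{1/2}$ is nondegenerate. Suppose that $a$ lies in its radical. We claim that $a_{(k)}\cT_{k+1/2}=0$ for all $k\geq0$. This holds for $k=0$. For $k>0$ and $y\in\cT_{k+1/2}$, we have
$$-k\,a_{(k)}y=L_1a_{(k-1)}y-a_{(k-1)}L_1y.$$
The first term vanishes by Lemma \ref{lem:simple}, and the second by induction. By skew-symmetry, the ideal generated by $a$ now has no component of weight zero. Lemma \ref{lem:simple} gives $a=0$.

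It follows that $\cT_{1/2}$ generates a copy of $\cB$, with its usual action of $G\times G$. A $\beta\gamma$-system in a nonnegatively graded vertex algebra is always a tensor factor, since its annihilation modes act locally nilpotently. Thus $\cT=\cB\otimes\cT'$, where $\cT'$ is the commutant of $\cB$.

By Lemma \ref{lem:char}(2), each of the two families of currents of $\cT$ is proportional to the corresponding family in $\cB$. Their zero modes agree on $\cT_{1/2}$, so the currents are equal. Hence $\cT^{\fg[t]}=\cB^{\fg[t]}\otimes\cT'$, and Lemma \ref{lem:char}(3) forces $\cT'=\C$.
\end{proof}

\begin{cor}\label{cor:insert}
The gluing of $\cB$ to the first puncture of $\bV(\one,\lambda_2,\dots,\lambda_b)$ is concentrated in degree zero, and is isomorphic to $\bV(\one,\sigma,\lambda_2,\dots,\lambda_b)$.
\end{cor}

\section{The case of a general puncture}
We now compute the Drinfeld--Sokolov reduction of a copy of $\cB$ whose second action has been gauged. Keep the notation of Section \ref{sec:DS}, assume that $d_1\geq2$, and write $V_1=F\oplus fV_2$, with $F$ spanned by the Jordan blocks of size one. Let $\lambda^+$ be the partition with column lengths
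$$d_1+d_2,\ d_3,\ \dots,\ d_s.$$
For $\lambda^+$ we use the decomposition $(V_1\oplus V_2)\oplus V_3\oplus\cdots$, and the nilpotent element that agrees with $f$ on $V_j$ for $j\geq3$.

Let $\fh$ be a semisimple Lie algebra, possibly zero, acting on $F$. Let it act by zero on $fV_2$ and on $V_j$ for $j\geq2$. Let $\cM$ be a vertex algebra graded by $\frac12\Z_{\geq0}$, with commuting weight one currents $J^\cM$ of $\fg$ at level $-n$ and of $\fh$ at level $-\kappa_\fh+d_1\tr_F$, whose zero modes act locally finitely.

\begin{thm}\label{thm:step}
There is an isomorphism of vertex algebras, preserving the degree,
$$H\big((\fh\ltimes\fn_\lambda)\oplus\fg,\ \cB\otimes\cM\big)\cong H\big(\fh\oplus(\fsl(V_1)\ltimes\fn_{\lambda^+}),\ \cS(F,V_1)\otimes\cM\big).$$
On the left, $\fn_\lambda$ uses the first action on $\cB$, and $\fg$ glues $\cB$ to $\cM$. On the right, $\fn_{\lambda^+}$ acts on $\cM$ and $\fsl(V_1)$ acts on both factors. On each side, $\fh$ acts on both factors. The isomorphism fixes the class of every element of $\cM$ that commutes with the currents of $\fg\oplus\fh$.
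\end{thm}

For $s=1$ the two sides are the same, so assume $s\geq2$. We interpolate between them by gauge data $(\fr_j,\cA_j)$, $1\leq j\leq s$. Let $V'_i\subseteq V'$ be the copy of $V_i$, and write $V_{\leq j}=V_1\oplus\cdots\oplus V_j$. Put
$$W_j=V'_{\leq j},\qquad\fn_j=\bigoplus_{i<k\leq j}\Hom(V_i,V_k),\qquad\fu_j=\bigoplus_{i<k,\ k>j}\Hom(V'_i,V'_k),$$
$$\fr_j=(\fh\ltimes\fn_j)\oplus(\fsl(W_j)\ltimes\fu_j),\qquad\cA_j=\cS(V_{\leq j},W_j)\otimes\cM.$$
Here $x$ has weight $0$ and $p$ has weight $1$. Extend $x$ to $\tilde x:V\to V'$ by the identity maps $V_k\to V'_k$ for $k>j$. The currents are
\begin{equation}\label{eq:stage}
\begin{aligned}
&J^\cM_\xi+\tr(px\xi),&&\xi\in\fh,\qquad&&\tr(px\xi)+\tr(f\xi),&&\xi\in\fn_j,\\
&J^\cM_\eta-\tr(p\eta x),&&\eta\in\fsl(W_j),\qquad&&J^\cM_\eta+\tr(\tilde xf\eta),&&\eta\in\fu_j,
\end{aligned}
\end{equation}
where $V'$ is identified with $V$ in forming $f\eta$. For $j=s$, this is the left side of Theorem \ref{thm:step}. The next two lemmas pass from $j$ to $j-1$; their proofs also show that \eqref{eq:stage} is a gauge datum for each $j$.

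\subsection{Fixing the gauge}
Fix $j\geq2$. We use Section 3 with $W=W_j$, $W'=W_{j-1}$ and $E=V_j=V'_j$. Note that $\dim W'\geq d_1\geq2$. Write
$$\fr_j=\fs\ltimes\fr',\qquad\fr'=(\fh\ltimes\fn_j)\oplus\fu_j,\qquad\cA_j=\cS(E,W)\otimes\cA',$$
and let $x_E,p_E$ be the generators of $\cS(E,W)$. Since $\fh\ltimes\fn_j$ kills $V_j$, the currents of $\fr'$ do not involve $p_E$. The equation $x_E=\iota$ is stable under $J_\infty K$, so substituting it in these currents gives a gauge datum $(\fk\ltimes\fr',\cA')$. We also put
$$\fa=\Hom(V_{\leq j-1},V_j),$$
which is an abelian ideal of $\fr_j$.

\begin{lemma}\label{lem:fix}
$H(\fr_j,\cA_j)\cong H(\fk\ltimes\fr',\cA')$.
\end{lemma}

\begin{proof}
In \eqref{eq:stage}, replace $x_E$ by $g\iota$, and replace $-\tr(p_E\eta x_E)$ by $J^L_\eta$. This leaves the OPEs unchanged, and the new currents commute with $J^R_\eta$ for $\eta\in\fk$. We compute the cohomology of
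$$\cC=C(\fk\oplus\fr_j,\ \cD\otimes\cA')$$
in two ways.

First, apply Lemma \ref{lem:stages} with $d$ the differential of $\fs$, and use Lemma \ref{lem:unit} with $\cN=\cA'\otimes\cE(\fr')\otimes\cE(\fk)$. The terms of $Q$ belonging to $\fk$ and to $\fr'$ are $d$-cocycles. Passing to their classes replaces $J^R_\eta$ by the extended current of $\eta$ in $\cA'\otimes\cE(\fr')$, and replaces $g\iota$ by $\iota$. By \eqref{eq:split}, the result is the element $Q$ for $(\fk\ltimes\fr',\cA')$. The relative conditions correspond as well, so $H(\cC)\cong H(\fk\ltimes\fr',\cA')$.

Second, let $d$ be the differential of $\fk$. Then
$$H^i(\cC,d)=C\big(\fr_j,\ H^i(\fk,\cD)\otimes\cA'\big),$$
and for $i=0$ this is $C(\fr_j,\cA_j)$ by Theorem \ref{thm:arc}(1). By Lemma \ref{lem:stages} and Theorem \ref{thm:arc}(2), it remains to show that this complex is acyclic for $i>0$.

Choose $\pi:V_{j-1}\to V_j$ with $\pi f|_{V_j}=1$, and with $\pi F=0$ if $j=2$. For $\zeta\in\End(V_j)$, the element $\zeta\pi\in\fa$ commutes with $\fh\oplus\fs$. Hence $b_{\zeta\pi}$ belongs to the relative complex. Let $\bar p$ be the $\Hom(W,V_{j-1})$-component of $p$. By \eqref{eq:db},
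$$\delta b_{\zeta\pi}=\tr\zeta+\tr(\zeta\pi\bar p\,x_E)+\sum_{e_k\notin\fa}b_{[\zeta\pi,e_k]}c^k.$$
Define an $e\times e$ matrix $\Theta$ of operators by letting $\tr(\zeta\Theta)$ be the $(-1)$st mode of the last two terms. The entries of $\Theta$ are chain maps, and the entries of $1+\Theta$ are null-homotopic. The fields $x_E$, $\bar p$, $b_\xi$ for $\xi\in\fa$, and $c^k$ for $e_k\notin\fa$ commute with one another. So the entries of $\Theta$ commute, and $\det\Theta$ acts on cohomology as $(-1)^e$.

On the other hand, $\det\Theta$ is locally nilpotent. To see this, take a vector $v$ in $H^i(\fk,\cD)\otimes\cA'\otimes\cE(\fr_j)$. Let $P$ be the supercommutative algebra generated by the modes of the fields just listed, modulo the annihilator of $v$. Almost all nonnegative modes vanish in $P$, so the entries of $\Theta$ act on $Pv$ through $P$. The remaining nonnegative modes are nilpotent in $P$, and so are all odd elements. Modulo nilpotent elements, we therefore have
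$$\det\Theta\equiv\det\big(\pi\bar p_{(-1)}\,(x_E)_{(-1)}\big).$$
By the Cauchy--Binet formula, the right side lies in the ideal generated by the maximal minors of $(x_E)_{(-1)}$. These are nilpotent in $P$ by Theorem \ref{thm:arc}(3). So a power of $\det\Theta$ kills $v$. Thus $\det\Theta$ is both invertible and locally nilpotent on the cohomology, which must vanish.
\end{proof}

\subsection{Solving the linear constraints}

\begin{lemma}\label{lem:solve}
$H(\fk\ltimes\fr',\cA')\cong H(\fr_{j-1},\cA_{j-1})$.
\end{lemma}

\begin{proof}
We have $\fk\ltimes\fr'=\fr_{j-1}\ltimes\fa$ and $\cA'=\cA_{j-1}\otimes\cS(V_{\leq j-1},V'_j)$. Write $x,p$ for the free fields of the first factor and $\gamma,\beta$ for those of the second. The current of $\xi\in\fa$ is $\tr(\beta\xi)+\tr(f\xi)$. After the automorphism $\beta\mapsto\beta-f|_{V_j}$, it becomes $\tr(\beta\xi)$, and Lemma \ref{lem:linear} applies. We check that the resulting currents are those of \eqref{eq:stage} for $j-1$.
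\begin{enumerate}
\item For $\xi\in\fh\ltimes\fn_{j-1}$, the extra term is $\tr(\beta\gamma\xi)$. It is unchanged by the automorphism, since $\xi fV_j=0$, and is then deleted.
\item For $\eta\in\Hom(W_{j-1},V'_j)$, the current $J^\cM_\eta-\tr(\beta\eta x)$ becomes $J^\cM_\eta+\tr(xf\eta)$.
\item For $\eta\in\fsl(W_{j-1})$, the current does not involve $\beta$ or $\gamma$.
\item For $\eta\in\fu_j$, the image of $f\eta$ lies in $V_j\oplus\cdots\oplus V_s$. On this subspace $\tilde x$ is the identity once $x_E=\iota$.
\end{enumerate}
In each case we obtain the required current.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
By Lemmas \ref{lem:fix} and \ref{lem:solve}, the left side is $H(\fr_1,\cA_1)$. Put $\fl=\fh\oplus\fsl(W_1)$ and $\ft=\Hom(W_1,V'_2)$. Then
$$\fr_1=\fl\ltimes(\ft\ltimes\fu_2),\qquad\cA_1=\cS(F,W_1)\otimes\cS(fV_2,W_1)\otimes\cM.$$
Here $\fu_2=\fn_{\lambda^+}$, and it acts by its Drinfeld--Sokolov currents on $\cM$. For a basis $e_i$ of $\ft$, put $y_i=\tr(xfe_i)$. These fields and their conjugates $\beta^i$ generate $\cS(fV_2,W_1)$. Applying \eqref{eq:split} twice gives
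$$Q=Q_\fl+\sum_i(\hat J_i+y_i)c^i+Q_{\fu_2},$$
where $\hat J_i$ is $J^\cM_{e_i}$ extended by the ghosts of $\fu_2$.

The $\hat J_i$ commute with $Q_{\fu_2}$. They also commute with one another, since $\ft$ is abelian and all trace forms vanish on it. Consider
$$\Phi=\sum_i\hat J_i\beta^i.$$
This commutes with $Q_{\fu_2}$. It also commutes with the extended currents of $\fl$, because it is $\fl$-invariant and $\ft$ is orthogonal to $\fl$. Moreover, $\Phi_{(0)}$ is locally nilpotent. Indeed, the modes of the $\hat J_i$ and $\beta^i$ all commute, and each term of $\Phi_{(0)}$ contains a nonnegative mode. On a given vector, almost all nonnegative modes vanish and the others are nilpotent.

Thus $\exp(-\Phi_{(0)})$ is an automorphism that preserves the relative subalgebra. It fixes $Q_\fl$, $Q_{\fu_2}$, $\hat J_i$ and $c^i$, and sends $y_i$ to $y_i-\hat J_i$. It therefore carries $Q$ to
$$Q_\fl+\sum_iy_ic^i+Q_{\fu_2}.$$
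This is the element $Q$ for $(\fl\ltimes\fu_2)\ltimes\ft$, where $\ft$ now commutes with $\fu_2$ and has currents $y_i$. Reassign weight $1$ to $y_i$ and weight $0$ to $\beta^i$. Lemma \ref{lem:linear} removes $\ft$ and $\cS(fV_2,W_1)$, and leaves the right side of the theorem. Each isomorphism used fixes the elements of $\cM$ that commute with $\fg\oplus\fh$.
\end{proof}

\section{Dualities involving linear quivers}

\subsection{Quiver tails}
Let $\lambda\neq(n)$, so that $d_1\geq2$, and put $n_j=d_1+\cdots+d_j$. For $\ell\geq s-1$, let
$$\fl_\ell=\bigoplus_{j=1}^{\ell}\fsl_{n_j},\qquad\cS_\ell=\bigotimes_{j=1}^{\ell}\cS(\C^{n_{j-1}}\oplus\C^{d_j-d_{j+1}},\C^{n_j}).$$
Let $\cM$ and $\fh$ be as in Theorem \ref{thm:step}, with $\fh$ acting trivially on $F$.

\begin{lemma}\label{lem:iterate}
For $\ell\geq s-1$, there is an isomorphism of vertex algebras, preserving the degree,
$$H\big(\fn_\lambda\oplus\fg^{\oplus\ell}\oplus\fh,\ \cB^{\otimes\ell}\otimes\cM\big)\cong H\big(\fl_\ell\oplus\fh,\ \cS_\ell\otimes\cM\big).$$
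On the left, the factors are glued in a chain and $\fn_\lambda$ acts at its free end. On the right, $\fsl_{n_\ell}\subseteq\fg$ also acts on $\cM$. The isomorphism fixes the elements of $\cM$ that commute with $\fg\oplus\fh$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:step} a total of $\ell$ times, each time including all other semisimple summands in $\fh$ and all other tensor factors in $\cM$. At the $j$th step, the partition has columns $n_j,d_{j+1},d_{j+2},\dots$. The space $F$ is then $\C^{n_{j-1}}\oplus\C^{d_j-d_{j+1}}$, and the summand $\fsl_{n_{j-1}}$ created in the previous step acts on $\C^{n_{j-1}}$. So this step exchanges one copy of $\cB$ for the $j$th factor of $\cS_\ell$, and one copy of $\fg$ for $\fsl_{n_j}$. After $\ell$ steps the partition is $\one$, and no Drinfeld--Sokolov reduction remains.
\end{proof}

\begin{thm}\label{thm:tail}
For $\lambda\neq(n)$, $b\geq3$ and $\ell\geq s-1$, the cohomology $H(\fl_\ell,\cS_\ell\otimes\bV_b)$ is concentrated in degree zero, and
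$$H(\fl_\ell,\ \cS_\ell\otimes\bV_b)\cong\bV(\lambda,\sigma^\ell,\one^{b-1}).$$
\end{thm}

\begin{proof}
Take $\cM=\bV_b$ and $\fh=0$ in Lemma \ref{lem:iterate}. On the left side, perform the gluings one at a time, starting next to $\bV_b$. Each is concentrated in degree zero by Corollary \ref{cor:insert}, so Lemma \ref{lem:stages} applies. The result is $H_\lambda(\bV(\one,\sigma^\ell,\one^{b-1}))$.
\end{proof}

\subsection{Linear quivers}
\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:conformal}, the differences $n_j-n_{j-1}$ are weakly decreasing. Choose $k$ with $n_k=n$. Then $\lambda$ has at most $k$ columns and $\mu$ has at most $r+1-k$. Their first columns have lengths $n_1\geq2$ and $n_r\geq2$.

Glue $r+1$ copies of $\cB$ in a chain. By Corollary \ref{cor:insert} and Lemma \ref{lem:stages},
$$H\big(\fn_\lambda\oplus\fg^{\oplus r},\ \cB^{\otimes(r+1)}\big)\cong\bV(\lambda,\sigma^{r+1},\one).$$
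Lemma \ref{lem:iterate} with $\ell=k-1$ identifies this with $H(\fr,\cA)$, where
$$\fr=\fl_{k-1}\oplus\fg^{\oplus(r-k+1)},\qquad\cA=\cS_{k-1}\otimes\cB^{\otimes(r-k+2)}.$$
The identification preserves the currents at the right end of the chain. Since $H(\fr,\cA)$ is concentrated in degree zero, Lemma \ref{lem:stages} gives
$$\bV(\lambda,\sigma^{r+1},\mu)\cong H(\fr\oplus\fn_\mu,\cA).$$

The two actions on $\cB$ are exchanged by an automorphism. We may therefore apply Lemma \ref{lem:iterate} from the right end, to $\mu$, with $\ell=r-k$. The gauge algebra becomes $\bigoplus_j\fsl_{n_j}$, and two copies of $\cB$ remain, on either side of the $k$th node. The two tails supply the $m_j$ flavors at each node $j\neq k$, and the factors joining adjacent nodes other than the $k$th.

Under $\fsl_{n_{k-1}}\oplus\fsl_n$, the left copy of $\cB$ is $\cS(\C^{n_{k-1}},\C^n)$ together with $n-n_{k-1}$ flavors at the $k$th node. Likewise, the right copy joins the nodes $k$ and $k+1$, and supplies $n-n_{k+1}$ flavors. These add up to $m_k$. After composing the actions of some summands $\fsl_{n_j}$ with $\theta$, which does not change the cohomology, we obtain the complex in \eqref{eq:quiver}.
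\end{proof}

\subsection{Argyres--Seiberg--Gaiotto duality}
\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:B}, the left side is $\bV(\one,\sigma^{n-1},\one)$. The partition $\sigma$ has $n-1$ columns, of lengths $2,1,\dots,1$. By Theorem \ref{thm:tail} with $\lambda=\sigma$, $\ell=n-2$ and $b=3$, the right side is $\bV(\sigma^{n-1},\one,\one)$. These are isomorphic by Theorem \ref{thm:Ar}(2). The last assertion is the case $n=3$, together with Theorem \ref{thm:Ar}(4).
\end{proof}

\begin{remark}
Theorem \ref{thm:step} uses the polarization of $\cB$ into $x$ and $p$. The bifundamental representation of an orthogonal and a symplectic group has no invariant polarization, and our results do not cover the orthosymplectic quivers of type $D$.
\end{remark}

\end{document}
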